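# Algebraicity of higher Green functions at all CM points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the value of a principal higher Green function at any CM point of an orthogonal Shimura variety, over any totally real base field, is an algebraic linear combination of logarithms of algebraic numbers, compatibly with the Galois action. Over $\mathbb Q$ this proves a conjecture of Yingkun Li in full. It also gives the Gross–Zagier algebraicity statement on Shimura curves over totally real fields. The new tool is a modularity criterion: a formal Hilbert Fourier series is modular as soon as its restrictions to modular curves are.

## 1. Introduction

### 1.1. Known results

Let $G^m_{r+1}$ be the $m$-th Hecke translate of the higher Green function for $\mathrm{SL}_2(\mathbb Z)$. Let $c(m)$ be finitely many integers with $\sum c(m)a_f(m)=0$ for all cusp forms $f$ of weight $2r+2$. Gross and Zagier [GZ, GKZ] conjectured that, at CM points of discriminants $D_1,D_2$, the number
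$$(D_1D_2)^{r/2}\sum_m c(m)\,m^r\,G^m_{r+1}(z_1,z_2)$$
is the logarithm of an algebraic number. After special cases due to Mellit [Me], Viazovska [V] proved this when $z_1,z_2$ lie in the same quadratic field.

The question extends to orthogonal Shimura varieties over $\mathbb Q$, where the CM field $E$ of a CM point can have any degree. The general statement is Li's Conjecture 1.6 in [Li]. The best previous results are these.

* Bruinier, Ehlen and Yang [BEY, Thm. 5.5] proved it for imaginary quadratic $E$.
* Li [Li, Thm. 1.3] proved it for the *difference* of the values at two points of one CM cycle. He also treated some quartic $E$ with $r$ even [Li, Thm. 1.7].
* Bruinier, Li and Yang [BLY, Thm. 1.5] proved it for biquadratic $E$, which settles the original conjecture. They leave the other quartic fields open and remark that $[E:\mathbb Q]>4$ needs new ideas.

I know of no such result over a base field other than $\mathbb Q$.

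### 1.2. New results

Let $k\subset\mathbb R$ be a totally real field, and call the inclusion its first place. Let $(V,Q)$ be a quadratic space over $k$ of signature $(n,2)$ at the first place, with $n\ge1$, and positive definite at the other real places. Put $b=n/2$ and fix $r\ge1$.

Let $L\subset V$ be an $\mathcal O_k$-lattice with $Q(L)\subset\mathfrak d_k^{-1}$, and let $L'$ be its dual for $\operatorname{Tr}Q$. For $\mu\in L'/L$ let $\varphi_\mu$ be the characteristic function of $\mu+\hat L$. Let $\mathbb D$ be the space of oriented negative planes in $V\otimes_k\mathbb R$, and let $K$ be a compact open subgroup fixing every $\varphi_\mu$. The Shimura variety
$$X(\mathbb C)=\mathrm{SO}(V)(k)\backslash\mathbb D\times\mathrm{SO}(V)(\mathbb A_{k,f})/K$$
has a canonical model over $k$. For totally positive $m\in k$, the higher Green function of the special divisor $Z(m,\mu)$ is [OT, Br, BEY]
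$$\Phi_{m,\mu}(z,h)=\sum_{x\in V,\ Q(x)=m}\varphi_\mu(h^{-1}x)\,\Omega\!\left(\frac{m}{Q(x_{z^\perp})}\right),$$
where
$$\Omega(y)=y^{b+r}\!\int_0^1\frac{s^r(1-s)^{b+r-1}}{(1-ys)^{b+r}}\,ds=\frac{r!\,\Gamma(b+r)}{\Gamma(b+2r+1)}\,y^{b+r}\,{}_2F_1(b+r,r+1;b+2r+1;y).$$

A *relation* is a finitely supported family $c(m,\mu)\in k$ such that $\sum c(m,\mu)a_f(m,\mu)=0$ for every Hilbert cusp form $f$ for the Weil representation of $L$ of weight
$$\mathbf w=(b+1+2r,\ b+1,\ \dots,\ b+1).$$
Put $\Phi_c=\sum c(m,\mu)m^r\Phi_{m,\mu}$. After collecting the terms with $x$ on a common line, $\Phi_c$ is smooth outside the support $Z_c$ of $\sum c(m,\mu)m^rZ(m,\mu)$.

For $k=\mathbb Q$, the principal part of a rational weakly holomorphic form $f$ of weight $1-b-2r$ is a relation. Up to a rational factor, $\Phi_c$ is then the function $\Phi^r(z,h,f)$ of [BEY, Li, BLY].

Let $\mathfrak z=[z,h]$ be a CM point, that is, a point whose Mumford–Tate group is a torus. Let $W\subset V$ be the smallest $k$-subspace with $z\subset W\otimes_k\mathbb R$, and put $V_0=W^\perp$. By [Z], the Hodge endomorphisms of $W$ form a CM field $E\supset k$ with $\dim_EW=1$. Let $F$ be its maximal totally real subfield. Then $Q|_W=\operatorname{Tr}_{F/k}Q_F$ for an $F$-valued form satisfying $Q_F(ax)=a\bar aQ_F(x)$.

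Embed $E$ in $\mathbb C$ by its action on the isotropic line attached to $z$. Put $k'=k$ if $F\ne k$, and $k'=E$ if $F=k$. Put $H=F\cdot k'(\mathfrak z)\subset E^{\rm ab}$.

**Theorem 1.** *Let $c$ be a relation, let $\mathfrak z\notin Z_c$ be a CM point, and let $\lambda_1,\dots,\lambda_d$ be a $\mathbb Q$-basis of $F$. There are an integer $\kappa\ge1$ and $\alpha_1,\dots,\alpha_d\in H^\times$ such that*
$$\Phi_c(\sigma\mathfrak z)=\frac1\kappa\sum_{i=1}^d\sigma(\lambda_i)\log|\sigma(\alpha_i)|\qquad\text{for all }\sigma\in\operatorname{Gal}(\bar{\mathbb Q}/k').$$

Li's conjecture is the case where $k=\mathbb Q$ and $\sigma$ fixes $E$. Thus Theorem 1 removes every restriction on $E$, allows any $k$, and covers automorphisms that move $F$. It does not bound $\kappa$ or factor the $\alpha_i$.

**Corollary 2.** *Let $\mathcal O$ be an order in a quaternion algebra over $k$ that is split at the first real place and at no other. Let $Q_r$ be the Legendre function of the second kind, and put*
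$$G^m_{r+1}(z_1,z_2)=-\sum_{x\in\mathcal O,\ \operatorname{Nrd}x=m}Q_r\big(\cosh \operatorname{dist}(z_1,xz_2)\big).$$
*Let $c(m)$ be a relation for $L=(\mathcal O,\operatorname{Nrd})$ supported on $\mu=0$. Let $z_i$ have CM by $k(\sqrt{D_i})$, with $(z_1,z_2)\notin Z_c$. Then $(D_1D_2)^{r/2}\sum c(m)m^rG^m_{r+1}(z_1,z_2)$ is a $k$-linear combination of numbers $\log|\alpha|$ with $\alpha\in\bar{\mathbb Q}^\times$.*

For $\mathcal O=M_2(\mathbb Z)$ this is the Gross–Zagier conjecture. The main theorem of [V] is the subcase where $D_1D_2$ is a square.

### 1.3. Method and credits

The use of Rankin–Cohen brackets and CM values of Borcherds products comes from [V, BEY]. Multiplying a Hilbert theta series by a cusp form, and the operator $B_g$ of §8, come from [Li]. Obtaining Green functions by holomorphic projection goes back to [GZ].

The new ingredient is Theorem 5. It transfers algebraicity from ordinary Borcherds products over $\mathbb Q$ to Hilbert modular objects. It is an automatic convergence theorem in the spirit of [BR, P], and like [P] it uses a quantitative Sturm bound. Those papers rely on Fourier–Jacobi expansions, which $\mathrm{SL}_2(F)$ does not have.

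For $F=\mathbb Q$, Theorem 1 with $\alpha_1\in E^{\rm ab}$ is [BEY, Thm. 5.5], and the descent to $H$ in §8 applies. We therefore prove it for $F\neq\mathbb Q$.

## 2. Preliminaries

For a totally real field $F$, let $\mathbb H^F$ be the product of upper half-planes indexed by its real places. Write $v=\operatorname{Im}\tau$, $e(x)=e^{2\pi ix}$ and $q^t=e(\sum t_i\tau_i)$. Let $d\mu$ be hyperbolic measure. The superscript $\Delta$ denotes restriction to the diagonal $\mathbb H$, and CT denotes the constant term. Put
$$T_\beta=\begin{pmatrix}1&\beta\\0&1\end{pmatrix},\qquad\delta_a=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}.$$
These matrices generate the Borel subgroup $B(F)$.

For a quadratic space $W$ over $F$, let $\mathcal S(W)$ be the space of Schwartz functions on $W\otimes\mathbb A_f$. The Weil representation gives a right action $\varphi|\gamma$ of $\mathrm{SL}_2(F)$, or of its metaplectic cover in odd dimension. We normalize it so that theta series satisfy $\theta(\varphi)|\gamma=\theta(\varphi|\gamma)$; see [Br, §3]. It depends only on $W\otimes\mathbb A_f$, and it is compatible with orthogonal sums and restriction of scalars.

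Any linear family of functions satisfying such an identity is called *equivariant*. Let $S_L$ be the span of the $\varphi_\mu$. Then $M_{\mathbf w,L}$ denotes the space of $\mathrm{SL}_2(\mathcal O_k)$-equivariant maps from $S_L$ to holomorphic modular forms of weight $\mathbf w$.

A Schwartz function is *rational* if it is $\mathbb Q$-valued. A modular form is *rational* if its Fourier coefficients at $\infty$ are.

Let $S_l$ be the space of cusp forms on $\mathbb H^F$ of parallel integral weight $l$. Let $M^!_w$ be the space of weakly holomorphic elliptic modular forms of integral weight $w$. In both spaces we allow all congruence levels. For $W$ of even dimension, $U=S_l\otimes\mathcal S(W)$ is the union of the finite-dimensional subspaces
$$U'=S_l(\Gamma(N))\otimes S_{L_1},\qquad L_1\subset W\text{ an even lattice}.\tag{1}$$

**Lemma 3.** *Let $P$ be a formal Fourier series supported on the totally nonnegative elements of a lattice in $k$. Let $g_i$ be nonzero holomorphic modular forms with no common zero in $\mathbb H^k$. If every $g_iP$ is a holomorphic modular form, then so is $P$.*

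*Proof.* The quotients $(g_iP)/g_i$ agree, so they glue to a holomorphic function. It is a modular form by Koecher's principle, or a weakly holomorphic one if $k=\mathbb Q$. Its expansion is $P$, because formal series have no zero divisors. ∎

**Lemma 4** (cf. [McG]).

1. *$S_l(\Gamma(N))$ has a rational basis.*
2. *$(M^!_w\otimes U')^{\mathrm{SL}_2(\mathbb Z)}$ is spanned by rational vectors.*
3. *If all entries of a weight $\mathbf w'$ after the first are equal, then $M_{\mathbf w',L}$ has a basis with coefficients in $k$.*

*Proof.* Let $\varsigma\in\operatorname{Aut}(\mathbb C)$ have cyclotomic character $\chi\in\hat{\mathbb Z}^\times$. For $\gamma\in\mathrm{SL}_2(\hat{\mathcal O})$ put $\gamma^\varsigma=\operatorname{diag}(\chi,1)\,\gamma\operatorname{diag}(\chi,1)^{-1}$.

Let $f$ be a congruence modular form whose weight is integral and fixed by $\varsigma$. By [Sh, §1], conjugating its coefficients gives a modular form $f^\varsigma$, and $(f|\gamma)^\varsigma=f^\varsigma|\gamma^\varsigma$. This extends to $M^!_w$ after multiplying by powers of the discriminant function. The same identity holds for Schwartz functions in even dimension. Indeed, conjugating the Weil representation by $\varsigma$ or by $\operatorname{diag}(\chi,1)$ has the same effect: it replaces the additive character $\psi$ by $\psi(\chi\,\cdot)$.

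So the spaces in (1) and (2) are stable under $\operatorname{Aut}(\mathbb C)$. For even $\dim V$, the space in (3) is stable under $\operatorname{Aut}(\mathbb C/k)$. A stable finite-dimensional space of sequences has a basis over the fixed field, namely its reduced echelon basis. In (2), apply this with the pole order bounded.

For odd $\dim V$, tensor $f\in M_{\mathbf w',L}$ with the vector-valued theta series $\theta_N$ of $(N\mathcal O_k,x^2)$. Then $f^\varsigma\otimes\theta_N$ is modular by the even case. The zero components of the $\theta_N$ tend to $1$ as $N\to\infty$, so they have no common zero. Lemma 3 now gives $f^\varsigma\in M_{\mathbf w',L}$. ∎

We quote two further results. For $f=\sum f_i\otimes u_i$ and a family $p$, write $\langle f,p\rangle=\sum f_i\,p(u_i)$.

**Serre duality** [B99, Thm. 3.1]. Let $p$ be a linear map from $U'$ to formal power series in a fractional power of $q$, equivariant in weight $w$ under $-1$ and $T_1$. Suppose that $\mathrm{CT}\langle f,p\rangle=0$ for all $f\in(M^!_{2-w}\otimes U')^{\mathrm{SL}_2(\mathbb Z)}$. Then $p$ is an $\mathrm{SL}_2(\mathbb Z)$-equivariant family of holomorphic modular forms of weight $w$.

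**Rationality of Borcherds products** ([B98], [HM, Thm. A]). Consider an even $\mathbb Z$-lattice of signature $(n',2)$ with $n'\ge1$. Let $f$ be a weakly holomorphic form of weight $1-n'/2$ for its dual Weil representation, with rational coefficients and $c_f(0,0)=0$. Then the regularized theta lift of $f$ is a rational multiple of $\log|\Psi|$. Here $\Psi$ is a rational function, *defined over $\mathbb Q$*, on the canonical model of the GSpin Shimura variety, and its divisor is supported on special divisors.

## 3. A modularity criterion

**Theorem 5.** *Let $F$ be totally real of degree $d\geq 2$, and let $w\ge1$ be an integer. Let $U$ be a complex right $\mathrm{SL}_2(F)$-module in which every vector is fixed by a congruence subgroup. Let*
$$u\mapsto P(u)=\sum_{t\in F,\ t\gg0}a_t(u)q^t$$
*be a linear map to formal series. Assume:*

*(a) $P(u|\gamma)=P(u)|_w\gamma$ for $\gamma\in B(F)$;*

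*(b) every $P(u)^\Delta$ converges on $\mathbb H$, and $P(u|\gamma)^\Delta=P(u)^\Delta|_{dw}\gamma$ for $\gamma\in\mathrm{SL}_2(\mathbb Z)$.*

*Then every $P(u)$ converges on $\mathbb H^F$, and $P:U\to S_w$ is $\mathrm{SL}_2(F)$-equivariant.*

By (a), the exponents of $P(u)$ lie in a lattice, so $P(u)^\Delta$ is a well-defined formal series. We need two lemmas.

**Lemma 6.** *For each weight $w>0$ there are constants $Y,C$ with the following property. Let $f$ be a cusp form of weight $w$ for any finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$, and write $f|\gamma=\sum_{\nu>0}c_\gamma(\nu)e(\nu\tau)$. Then*
$$\|f\|:=\sup v^{w/2}|f|\le C\max_{\gamma\in\mathrm{SL}_2(\mathbb Z)}\sum_{\nu\le Y}|c_\gamma(\nu)|\,\nu^{-w/2}.$$

*Proof.* Replacing $f$ by some $f|\gamma$, assume that the supremum is attained at a point with $v\ge\sqrt3/2$. Fix a Schwartz function $\chi$ on $\mathbb R$ such that $0\le\hat\chi\le1$, $\hat\chi=1$ on $[-\frac12,\frac12]$, and $\hat\chi=0$ outside $[-1,1]$. Put
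$$f_1(\tau)=\int_{\mathbb R} f(\tau-x)\,Y\chi(Yx)\,dx=\sum_\nu\hat\chi(\nu/Y)\,c_1(\nu)\,e(\nu\tau).$$
On the line $v=1/2$ we have $|f-f_1|\le C'\|f\|$, where $C'=2^{w/2}(1+\|\chi\|_1)$. All exponents of $f-f_1$ exceed $Y/2$. The Schwarz lemma therefore gives
$$|f-f_1|\le C'\|f\|\,e^{-\pi Y(v-1/2)}\qquad(v\ge1/2).$$
If $Y$ is large in terms of $w$, then $v^{w/2}|f-f_1|\le\|f\|/2$ for all $v\ge\sqrt3/2$. Hence $\|f\|\le2\sup v^{w/2}|f_1|$. Finally, $v^{w/2}e^{-2\pi\nu v}\ll\nu^{-w/2}$. ∎

**Lemma 7.** *Fix $s\ge1$ and $\varepsilon>0$. There is a constant $C$ such that the following holds for all large $T$. Let $a:\mathbb Z^s\to\mathbb C$ be supported in the box $|x|\le T$. Suppose that*
$$\Sigma(x,M)=\sum_{y\in\mathbb Z^s}a(x+My)$$
*satisfies $|\Sigma(x,M)|\le\mathcal E$ for all $x$ and all integers $1\le M\le\varepsilon T$. Then $\max|a|\le T^C\mathcal E$.*

*Proof.* Let $I=\{y\in\mathbb Z^s:0<|y|\le6/\varepsilon\}$ and $M_0=\lceil\varepsilon T/2\rceil$. For $|x|\le2T$ and $M\ge M_0$, only $y\in I\cup\{0\}$ contribute to $\Sigma(x,M)$. Take $T$ so large that $M_0+\#I\le\varepsilon T$ and $\sum_{y\in I}|y|\le T/2$.

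Consider the commuting operators
$$D_y\Sigma(x,M)=\Sigma(x-y,M+1)-\Sigma(x,M).$$
The operator $D_y$ kills the term $a(x+My)$. On the term $a(x)$ it acts as $\nabla_ya(x)=a(x-y)-a(x)$. Hence, for $|x|\le3T/2$,
$$\Big(\prod_{y\in I}\nabla_y\Big)a(x)=\Big(\prod_{y\in I}D_y\Big)\Sigma(x,M_0).$$
The left side vanishes for all other $x$, so it is everywhere bounded by $2^{\#I}\mathcal E$.

A function $a'$ supported in $|x|\le3T/2$ satisfies $a'(x)=\sum_{i\ge1}\nabla_ya'(x+iy)$, with at most $4T+1$ nonzero terms. Removing the operators $\nabla_y$ one at a time gives $\max|a|\le(8T+2)^{\#I}\mathcal E$. ∎

*Proof of Theorem 5.* Since $\mathrm{SL}_2(\mathbb Q)=\mathrm{SL}_2(\mathbb Z)B(\mathbb Q)$, the family $P^\Delta$ is $\mathrm{SL}_2(\mathbb Q)$-equivariant. Its members are cusp forms.

Fix $u_0\in U$. Choose representatives $\xi_1=1,\xi_2,\dots$ of the finite set $\mathrm{SL}_2(\mathcal O_F)\backslash\mathrm{SL}_2(F)/B(F)$. The set
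$$\mathcal U=\{u_0|\kappa\xi_i:\ \kappa\in\mathrm{SL}_2(\mathcal O_F),\ i\ge 1\}$$
is finite. So the exponents of all $P(u)$ with $u\in\mathcal U$ lie in one fractional ideal $\mathfrak a$. Let $\mathfrak a^\vee$ be its trace dual, and put
$$\mathcal A(T)=\max\{|a_t(u)|:u\in\mathcal U,\ \operatorname{Tr}t\le T\}.$$
The constants below depend only on these data.

*Step 1: restriction to the curves $(\tau+\beta)/M$.* Take $u=u_0|\kappa\xi_i\in\mathcal U$, $\beta\in\mathfrak a^\vee$ and an integer $M\ge1$. Consider the cusp form
$$f(\tau)=P(u|T_{\beta/M})^\Delta(\tau/M)=\sum_ta_t(u)\,e\Big(\frac{\operatorname{Tr}t\beta}M\Big)\,e\Big(\frac{\tau\operatorname{Tr}t}M\Big).$$
We claim that, uniformly in $\beta$ and $M$,
$$\|f\|\ll M^{C}\mathcal A(C_0M).\tag{2}$$

For $\gamma=\left(\begin{smallmatrix}a_1&a_2\\a_3&a_4\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb Z)$ put $\gamma'=\left(\begin{smallmatrix}a_1&a_2/M\\Ma_3&a_4\end{smallmatrix}\right)$. Then $(f|\gamma)(\tau)=P(u|T_{\beta/M}\gamma')^\Delta(\tau/M)$. Write
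$$\kappa\,\xi_i\,T_{\beta/M}\,\gamma'=\kappa'\xi_{i'}\begin{pmatrix}y&*\\0&y^{-1}\end{pmatrix},\qquad\kappa'\in\mathrm{SL}_2(\mathcal O_F).$$
The first column of $T_{\beta/M}\gamma'$ is $(a_1+\beta a_3,\ Ma_3)$, and its entries lie in a fixed fractional ideal. Hence $y$ also lies in a fixed fractional ideal, so $|\mathrm Ny|\gg1$.

The units $\epsilon$ with $\xi_{i'}\delta_\epsilon\xi_{i'}^{-1}\in\mathrm{SL}_2(\mathcal O_F)$ form a subgroup of finite index, and we may multiply $y$ by any of them. By Dirichlet's unit theorem we may therefore assume that all conjugates of $y$ have absolute value $\asymp|\mathrm Ny|^{1/d}$.

Put $u'=u_0|\kappa'\xi_{i'}\in\mathcal U$. By (a),
$$(f|\gamma)(\tau)=(\mathrm Ny)^w\sum_t\zeta_t\,a_t(u')\,e(\nu_t\tau),\qquad|\zeta_t|=1,\quad\nu_t=\frac{\operatorname{Tr}(ty^2)}M\asymp\frac{|\mathrm Ny|^{2/d}\operatorname{Tr}t}M.$$
Since $\operatorname{Tr}t\gg1$, we have $\nu_t\gg1/M$. If $\nu_t\le Y$, then $\operatorname{Tr}t\le C_0M$ and $|\mathrm Ny|\ll M^{d/2}$. There are $O(M^d)$ such $t$. Lemma 6 now gives (2).

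*Step 2: a recursion.* Let $s\le T$ and $M\le T/(2C_0)$. By Hecke's bound, the coefficient of $e(s\tau/M)$ in $f$ is $O(T^{dw/2}\|f\|)$.

Take $t\in\mathfrak a$ of trace $s$. Multiply that coefficient by $e(-\operatorname{Tr}(t\beta)/M)$ and average over $\beta\in\mathfrak a^\vee/M\mathfrak a^\vee$. With $\mathfrak a_0=\{y\in\mathfrak a:\operatorname{Tr}y=0\}\cong\mathbb Z^{d-1}$, we obtain
$$\Big|\sum_{y\in\mathfrak a_0}a_{t+My}(u)\Big|\ll T^{C'}\mathcal A(T/2).$$
The totally positive elements of trace $s$ lie in a box of size $O(T)$ in a coset of $\mathfrak a_0$. Lemma 7 gives $\mathcal A(T)\le T^{C''}\mathcal A(T/2)$ for large $T$. Therefore $\mathcal A(T)\le\exp(O(\log^2T))$, and $P(u_0)$ converges locally uniformly on $\mathbb H^F$.

*Step 3: modularity.* Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and put $\mathcal D(u)=P(u)|S-P(u|S)$. By (b), $\mathcal D(u)^\Delta=0$ for every $u$. By (a) and the identity $\delta_aS=S\delta_a^{-1}$, we have $\mathcal D(u|\delta_a)=\mathcal D(u)|\delta_a^{-1}$.

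So the holomorphic function $\mathcal D(u)$ vanishes at the points $ia^{-2}$ with $a\in F^\times$. These points are dense in $i\mathbb R_{>0}^d$, hence $\mathcal D(u)=0$. Finally, $B(F)$ and $S$ generate $\mathrm{SL}_2(F)$. ∎

## 4. Holomorphic projection in one variable

Let $w>1$. Let $N(\tau_1,\tau')$ be a smooth function on a product of half-planes, holomorphic in $\tau'$. Call $N$ *integrable* if $|N|\,v_1^w\,|\tau_1+i|^{-w}$ is $d\mu$-integrable on $\mathbb H\times\mathcal K$ for every compact set $\mathcal K$ of values of $\tau'$. For such $N$ put
$$\Pi N(\tau_1,\tau')=\frac{w-1}{4\pi}\int_{\mathbb H}N(\zeta,\tau')\Big(\frac{\tau_1-\bar\zeta}{2i}\Big)^{-w}(\operatorname{Im}\zeta)^w\,d\mu(\zeta).$$
The mean value inequality in $\tau'$ shows that the integral converges locally uniformly. So $\Pi N$ is holomorphic.

Slash operators of weight $w$ in $\tau_1$, and any weight in $\tau'$, preserve integrability. This is because a Möbius map changes $v_1/|\tau_1+i|^2$ by a bounded factor. They commute with $\Pi$, by the invariance of the Bergman kernel. Also $\Pi N=N$ for holomorphic integrable $N$, by the mean value property in the disc model. We conclude:

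**(Π1)** If each $N(\varphi)$ is integrable and each $N(\varphi)|\gamma-N(\varphi|\gamma)$ is holomorphic, then $N-\Pi N$ is equivariant.

Now suppose that $N=\sum_m a_m(v_1)q^m$ is periodic under a lattice. Let $I$ be the mean of $|N|$ over the real torus. Summing over translates in $\operatorname{Re}\tau_1$ shows that $N$ is integrable provided that
$$\int_0^\infty I\cdot v_1^{w-2}(1+v_1)^{1-w}\,dv_1\quad\text{is locally bounded in }v'.\tag{3}$$
Since $\Pi$ commutes with translations, it acts on each Fourier term separately, by the usual formula [GZ, §IV.5]:
$$\Pi N=\sum_{m_1>0}q^m\,\frac{(4\pi m_1)^{w-1}}{\Gamma(w-1)}\int_0^\infty a_m(v)\,e^{-4\pi m_1v}\,v^{w-2}\,dv.\tag{4}$$

## 5. The conjugates of a CM point

Return to Theorem 1, with $d=[F:\mathbb Q]\ge2$. Replacing $L$ and $K$ by $hL$ and $hKh^{-1}$, we may assume that $\mathfrak z=[z,1]$. The rational space $W_{\mathbb Q}=(W,\operatorname{Tr}_{F/\mathbb Q}Q_F)$ has signature $(2d-2,2)$.

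Let $\mathcal Y$ be the infinite-level Shimura variety attached to $\operatorname{Res}_{k/\mathbb Q}\mathrm{SO}(W,Q)$ and the orbit $\mathbb D_W$ of $z$. Its reflex field is $k'$, and
$$\mathcal Y(\mathbb C)=\mathrm{SO}(W)(k)\backslash\mathbb D_W\times\mathrm{SO}(W)(\mathbb A_{k,f}).$$
By the theory of canonical models [D], the right translations on $\mathcal Y$ are defined over $k'$. So are the maps from $\mathcal Y$ to $X$ and to the Shimura varieties of $\mathrm{SO}(W_{\mathbb Q})$.

For $\sigma\in\mathcal G=\operatorname{Gal}(\bar{\mathbb Q}/k')$ write $\sigma[z,1]=[z_\sigma,h_\sigma]$ in $\mathcal Y$. Put $W_\sigma=h_\sigma^{-1}W\subset W\otimes\mathbb A_f$.

**Lemma 8.** *$W_\sigma$ is an $E$-line on which $Q_F$ is $F$-valued. It is negative definite at the place $j=\sigma|_F$ and positive definite at the other real places. Under $h_\sigma:W_\sigma\to W$, its plane at $j$ corresponds to $z_\sigma$.*

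*Proof.* The norm-one group $E^1$ fixes $[z,1]$ under right translation, so it also fixes $\sigma[z,1]$. Thus, for $a\in E^1$, the element $h_\sigma ah_\sigma^{-1}$ is $k$-rational and fixes $z_\sigma$.

For each $s\ge1$, the $s$-th powers in $E^1$ are Zariski dense in the norm-one torus. The characters of this torus on $E\otimes\mathbb C$ are distinct, so these powers span $E$ over $\mathbb Q$. In particular $W_\sigma$ is $E$-stable.

For $x\in W_\sigma$ and $a\in F$ we have $\operatorname{Tr}_{F/\mathbb Q}(aQ_F(x))=\frac12\operatorname{Tr}_{k/\mathbb Q}(ax,x)\in\mathbb Q$. Hence $Q_F(x)\in F$. The negative plane $z_\sigma$ is $E$-stable, so it is the plane at one real place $j$ of $F$. The signature of $W_{\mathbb Q}$ forces positivity at the other places.

It remains to identify $j$. This is clear if $F=k$. Otherwise put $s=\dim_kW-2>0$. Let $\iota_\sigma:E\to\mathbb C$ be the action on the isotropic line $\mathfrak l$ attached to $z_\sigma$, so that $j=\iota_\sigma|_F$.

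The tangent space of $\mathcal Y$ at $\sigma[z,1]$ may be computed at any neat level, and equals $\operatorname{Hom}(\mathfrak l,\mathfrak l^\perp/\mathfrak l)$. An element $a\in E^1$ acts on it through $(h_\sigma ah_\sigma^{-1})^{-1}$, with determinant $\iota_\sigma(a)^s$. Translations are defined over $k'$, so $\iota_\sigma(a)^s=\sigma(\iota_1(a))^s$. The $s$-th powers span $E$, so $\iota_\sigma=\sigma\circ\iota_1$. ∎

Let $R$ be the space of locally constant functions $\mathcal G\to\mathbb C$. Make it an $F$-vector space by
$$(\lambda\cdot\phi)(\sigma)=\sigma(\lambda)\,\phi(\sigma).$$
The subfield $k$ acts by ordinary scalars. Let $\Lambda\subset R$ be the $\mathbb Q$-span of the functions $\sigma\mapsto\log|\sigma\alpha|$ with $\alpha\in\bar{\mathbb Q}^\times$. Our goal is to show that $\sigma\mapsto\Phi_c(\sigma\mathfrak z)$ lies in $F\Lambda$.

From now on all objects depend on $\sigma$, and $j=\sigma|_F$. For $x\in W_\sigma$ put $\rho(x)=-\sigma(Q_F(x))$, which is positive for $x\ne0$. Regard $W$ as a binary space over $F$. For $\varphi\in\mathcal S(W)$ put
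$$\theta(\varphi)=v_j\sum_{x\in W_\sigma}\varphi(x)\,e^{-4\pi\rho(x)v_j}\,q^{Q_F(x)}.$$
This Siegel theta series is $\mathrm{SL}_2(F)$-equivariant, of weight $-1$ at $j$ and weight $1$ elsewhere. The action on $\mathcal S(W)$ does not depend on $\sigma$, because $W_\sigma\otimes\mathbb A_f=W\otimes\mathbb A_f$.

For fixed $\varphi$, sums of this kind are locally constant in $\sigma$. Indeed, for $\sigma'$ near $1$ the reciprocity law gives $\sigma'[z,1]=[z,a]$, with $a$ a norm-one finite idele of $E$ near $1$. Then $W_{\sigma\sigma'}=a^{-1}W_\sigma$, and $a$ preserves both $Q_F$ and $\varphi$.

For $f=\sum f_i\otimes\varphi_i\in(M^!_{2-d}\otimes\mathcal S(W))^{\mathrm{SL}_2(\mathbb Z)}$ put $c_0(f)=\mathrm{CT}\sum f_i\,\varphi_i(0)$. Let $\mathcal F_T$ be the standard fundamental domain truncated at height $T$, and define
$$\Theta(f)=\lim_{T\to\infty}\Big(\int_{\mathcal F_T}\langle f,\theta^\Delta\rangle\,d\mu-c_0(f)\log T\Big)\in R.$$
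This is Borcherds's regularized lift for $W_{\mathbb Q}$, evaluated at $\sigma[z,1]$.

**Lemma 9.** *There is $A\in R$ such that $\Theta(f)+c_0(f)A\in\Lambda$ for all rational $f$.*

*Proof.* No nonzero vector of $W$ is orthogonal to $z$, so $[z,1]$ lies on no special divisor for $W_{\mathbb Q}$. Lift it to an algebraic point $\tilde z$ of the GSpin Shimura variety.

If $c_0(f)=0$, then by §2 the function $\Theta(f)$ is a rational multiple of $\sigma\mapsto\log|\Psi(\sigma\tilde z)|=\log|\sigma\Psi(\tilde z)|$. So $\Theta(f)\in\Lambda$. Hence the $\mathbb Q$-linear map $f\mapsto\Theta(f)\bmod\Lambda$ factors through $c_0$. ∎

Fix such an $A$, and put
$$\eta(\varphi)=\varphi(0)(A-\log v_j)+\sum_{0\ne x\in W_\sigma}\varphi(x)\,\Gamma\big(0,4\pi\rho(x)v_j\big)\,q^{Q_F(x)}.$$
This function is holomorphic in all variables except $\tau_j$, and
$$\frac{\partial\eta(\varphi)}{\partial\bar\tau_j}=-\frac{i}{2v_j^2}\,\theta(\varphi).\tag{5}$$
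It follows that $\eta(\varphi)|_1\gamma-\eta(\varphi|\gamma)$ is holomorphic for all $\gamma\in\mathrm{SL}_2(F)$.

We will use two elementary bounds:
$$\Gamma(0,y)\le e^{-y}\log(1+1/y),\qquad\rho(x)^{-1}\ll\prod_{i\ne j}Q_F(x)_i.\tag{6}$$
The second holds for nonzero $x$ in a fixed lattice, because the norm of $Q_F(x)$ is then bounded away from $0$.

## 6. The key proposition

Let $l\ge4$ and $U=S_l\otimes\mathcal S(W)$. Keep the $v_i$ with $i\neq j$ in a compact set. Then (6) gives $\eta(\varphi)\ll(1+|\log v_j|)(1+v_j^{-1})$, while every $g\in S_l$ satisfies $g\ll v_j^{-l/2}$. So $g\eta(\varphi)$ satisfies (3) in the variable $\tau_j$, with $w=l+1$. Projecting in that variable, define
$$P(g\otimes\varphi)=\Pi\big(g\,\eta(\varphi)\big)=\sum_{t\gg0}a_t(g\otimes\varphi)\,q^t,\qquad a_t:U\to R.$$
Here $t_j>0$ by (4), and $t_i>0$ for $i\ne j$ because $g$ is cuspidal. By (Π1),
$$g\otimes\varphi\mapsto g\,\eta(\varphi)-P(g\otimes\varphi)\quad\text{is }\mathrm{SL}_2(F)\text{-equivariant of weight }l+1.\tag{7}$$

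Let $\ell:R\to\mathbb C$ be a $\mathbb Q$-linear map vanishing on $\Lambda$. For rational $u\in U$ put $P^\ell(u)=\sum\ell(a_t(u))q^t$. Extend this $\mathbb C$-linearly to $U$, using Lemma 4(1).

**Proposition 10.** *$P^\ell$ is an $\mathrm{SL}_2(F)$-equivariant map $U\to S_{l+1}$.*

*Proof.* We check the hypotheses of Theorem 5.

*Translations.* Fix $\beta\in F$. Split a rational cusp form according to the value of $e(\operatorname{Tr}t\beta)$ on its exponents $t$. Each piece is rational, and is a cusp form because it is a finite combination of translates. Split a rational Schwartz function in the same way, according to the value of the additive character at $\beta Q_F(x)$.

This shows that $U$ is spanned by rational eigenvectors of $T_\beta$. Let $u$ be one, with eigenvalue $\zeta$. Since $\eta$ and $P$ are equivariant under $T_\beta$, we have $a_t(u)=0$ unless $e(\operatorname{Tr}t\beta)=\zeta$. The same then holds for $\ell(a_t(u))$. So $P^\ell$ is equivariant under $T_\beta$.

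*Diagonal matrices.* We have $(\varphi|\delta_a)(x)=\mathrm N(a)\varphi(a^{-1}x)$ and $g|\delta_a=\mathrm N(a)^lg(a^2\tau)$. So $\delta_a$ preserves rationality. The definition of $\eta$ gives
$$\eta(\varphi)|\delta_a=\eta(\varphi|\delta_a)-2\,\mathrm N(a)\varphi(0)\log|\sigma a|.$$
Hence
$$P(g\otimes\varphi)|\delta_a=P\big((g\otimes\varphi)|\delta_a\big)-2\,\mathrm N(a)\varphi(0)\log|\sigma a|\cdot g|\delta_a.$$
For rational $g$ and $\varphi$, the last term has coefficients in $\Lambda$, so $\ell$ kills it. This proves (a).

*Diagonal restriction.* Fix $U'$ as in (1), and take a rational vector
$$f=\sum f_i\otimes g_i\otimes\varphi_i\in\big(M^!_{2-d(l+1)}\otimes U'\big)^{\mathrm{SL}_2(\mathbb Z)}.$$
Then $\tilde f=\sum f_i\,g_i^\Delta\otimes\varphi_i$ is rational and invariant of weight $2-d$. By (7), the differential form
$$\omega=\big(\langle\tilde f,\eta^\Delta\rangle-\langle f,P^\Delta\rangle\big)\,d\tau$$
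is $\mathrm{SL}_2(\mathbb Z)$-invariant. By (5), $d\omega=\langle\tilde f,\theta^\Delta\rangle\,d\mu$. Stokes' theorem gives
$$\int_{\mathcal F_T}\langle\tilde f,\theta^\Delta\rangle\,d\mu=\mathrm{CT}\langle f,P^\Delta\rangle-c_0(\tilde f)(A-\log T)-\sum_{x\ne0}c_{\tilde f}\big(-\operatorname{Tr}Q_F(x),x\big)\,\Gamma(0,4\pi\rho(x)T).$$
In the last sum, $\operatorname{Tr}Q_F(x)$ is bounded above. So the number of terms with $\rho(x)\le y$ is finite and grows polynomially in $y$. The coefficients $c_{\tilde f}$ that occur are $O(e^{C\sqrt{\rho(x)}})$. The sum therefore tends to $0$ as $T\to\infty$. By Lemma 9,
$$\mathrm{CT}\langle f,P^\Delta\rangle=\Theta(\tilde f)+c_0(\tilde f)A\in\Lambda.$$

The left side is a finite rational combination of values $a_t(u)$ with $u$ rational. Applying $\ell$ gives $\mathrm{CT}\langle f,(P^\ell)^\Delta\rangle=0$. By Lemma 4(2) this holds for every invariant $f$. Serre duality now gives (b). ∎

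## 7. The Green function as a holomorphic projection

Let
$$J(X,Y)=\sum_{s=0}^r(-1)^s\binom rs\binom{r+b-1}sX^sY^{r-s}$$
be the Rankin–Cohen polynomial for the weights $(1,b)$.

Let $\Xi$ be a smooth function on $\mathbb H^F\times\mathbb H^k$. Define a function $\mathcal C\Xi$ on $\mathbb H^k$ in three steps.

1. Keep $\zeta=\tau_j$ free. Set every other variable of $\mathbb H^F$ equal to the variable of $\mathbb H^k$ at the place below it.
2. Apply $J(\partial_\zeta,\partial_{\tau_1})$, where $\partial_\tau=\frac1{2\pi i}\frac\partial{\partial\tau}$.
3. Set $\zeta=\tau_1$.

Note that $j$ lies above the first place of $k$. Step 1 turns weight $1$ on $\mathbb H^F$ and weight $\frac12\dim V_0$ on $\mathbb H^k$ into weight $1$ in $\zeta$, weight $b$ in $\tau_1$, and weight $b+1$ elsewhere. So $\mathcal C$ intertwines these slash operators with the slash operator of weight $\mathbf w$. This covariance of Rankin–Cohen brackets is a chain rule identity, so it holds for smooth functions too.

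Let $\theta_0$ be the holomorphic theta series of the definite space $V_0$. On $\mathcal S(V)=\mathcal S(W)\otimes\mathcal S(V_0)$ define
$$N(\varphi_1\otimes\varphi_0)=\mathcal C\big(\eta(\varphi_1)\,\theta_0(\varphi_0)\big).$$
Now let $\Pi$ be the projection in $\tau_1$, of weight $w=b+1+2r$.

**Proposition 11.** *The functions $N(\varphi)$ are integrable, and $N-\Pi N$ is equivariant of weight $\mathbf w$. We have $\Pi N(\varphi_\mu)=\sum_{m\gg0}\pi(m,\mu)q^m$ with $\pi(m,\mu)\in R$, and*
$$\sum c(m,\mu)\,\pi(m,\mu)\equiv\big(\sigma\mapsto\Phi_c(\sigma\mathfrak z)\big)\pmod{k\Lambda}.\tag{8}$$
*If $V_0=0$, then (8) is an equality.*

*Proof.* Write $N(\varphi)=\sum\varphi(x)N_x$, where $x=(x_W,x_0)$ runs over $W_\sigma\oplus V_0$. Put
$$m=Q(x),\qquad\rho=\rho(x_W),\qquad p=m+\rho=Q(x_{z_\sigma^\perp}),\qquad v=v_1.$$
We have $\Gamma(0,4\pi\rho v)=\int_0^\infty e^{-4\pi(X+\rho)v}\frac{dX}{X+\rho}$. The operator $\partial_\zeta$ multiplies $e^{-4\pi(X+\rho)\operatorname{Im}\zeta}e(-\rho\zeta)$ by $X$. Therefore
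$$N_x=\begin{cases}\displaystyle q^m\int_0^\infty J(X,p)\,e^{-4\pi(X+\rho)v}\,\frac{dX}{X+\rho},&x_W\ne0,\\[3mm] q^m\,J(\partial_{\tau_1},m)(A-\log v),&x_W=0.\end{cases}\tag{9}$$

*Convergence.* Keep the $v_i$ with $i\ge2$ in a compact set. For $s\ge1$ we have $\int_0^\infty X^se^{-4\pi Xv}\frac{dX}{X+\rho}\ll v^{-s}$. For $s=0$ use (6), noting that the other conjugates of $Q_F(x_W)$ are at most $\max(p,m_2,m_3,\dots)$. Absorbing polynomial factors into the exponential, we get in all cases
$$N_x\ll v^{-r}(1+|\log v|)\exp\Big(-\pi(p+\rho)v-\pi\sum_{i\ge2}m_iv_i\Big).$$

Choose an orthogonal $k$-basis of $W_\sigma\oplus V_0$. When the exponential is summed over a lattice, each of the $n+2$ coordinates contributes a factor $O(1+v^{-1/2})$. If $Q(x)=m$ is prescribed, then $n+1$ coordinates determine the last one up to sign. So the restricted sum is $O((1+v^{-1/2})^{n+1})$, uniformly in $m$.

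By Parseval's identity, $I^2$ is at most the largest Fourier term times the sum of all Fourier terms, in absolute value. Thus
$$I\ll v^{-r}(1+|\log v|)(1+v^{-b-3/4}).$$
The integrand in (3) is $O(v^{r-7/4}|\log v|)$ near $0$ and $O(v^{-r-1}\log v)$ near $\infty$. Since $r\ge1$, the function $N(\varphi)$ is integrable.

Each $N(\varphi)|\gamma-N(\varphi|\gamma)$ is holomorphic, so (Π1) gives the equivariance. The bound for prescribed $m$ allows us to apply (4) to each $N_x$ separately. Only totally positive $m$ survive.

*Terms with $x_W\ne0$.* For $m>0$, formulas (4) and (9) give
$$\Pi N_x=q^m\,m^{b+2r}\int_0^\infty\frac{J(X,p)}{(X+p)^{b+2r}}\,\frac{dX}{X+\rho}.$$
We use the Rodrigues formula
$$\frac{J(X,p)}{(X+p)^{b+2r}}=\frac1{r!}\frac{d^r}{dX^r}\frac{X^r}{(X+p)^{b+r}}.$$
By homogeneity it suffices to check this for $p=1$. There it is Euler's transformation
$${}_2F_1(b+r,r+1;1;-X)=(1+X)^{-b-2r}\,{}_2F_1(1-b-r,-r;1;-X).$$
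Integrate by parts $r$ times, and then substitute $s=X/(X+\rho)$. This gives
$$\Pi N_x=q^m\,m^{b+2r}\int_0^\infty\frac{X^r\,dX}{(X+p)^{b+r}(X+\rho)^{r+1}}=m^r\,\Omega(m/p)\,q^m.$$

*Terms with $0\ne x\in V_0$.* By (9), $N_x=m^r\big(A+\log m+\phi(mv)\big)q^m$ for a function $\phi$ independent of $x$. So (4) gives
$$\Pi N_x=m^r(A+C+\log m)\,q^m,$$
with $C$ independent of $x$.

The hypothesis $\mathfrak z\notin Z_c$ says that $\sum_{x,\mu}c(Q(x),\mu)\varphi_\mu(x)Q(x)^r=0$ when $x$ runs over any one line in $V_0$. So these lines contribute nothing to $\Phi_c(\sigma\mathfrak z)$, and the terms $A+C$ cancel on the left of (8). The terms $c(m,\mu)m^r\log m$ lie in $k\Lambda$. The terms with $x_W\ne0$ sum to $\Phi_c(z_\sigma,h_\sigma)=\Phi_c(\sigma\mathfrak z)$. ∎

## 8. Proofs of the main results

*Proof of Theorem 1.* Let $\ell:R\to F\subset\mathbb C$ be any $F$-linear map vanishing on $F\Lambda$. We apply $\ell$ to Fourier series coefficientwise, on rational vectors. We claim that
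$$\ell(\Pi N)\in M_{\mathbf w,L}.\tag{10}$$

Let $g$ be a rational cusp form for $\mathrm{SL}_2(\mathcal O_F)$, of even weight $l\ge4$, whose restriction $g_0$ to $\mathbb H^k$ is nonzero. As $g$ and $l$ vary, the forms $g_0$ have no common zero. This follows from the Baily–Borel embedding and Lemma 4(1).

Put $P_g(\varphi)=P(g\otimes\varphi)$, and define $P_g^\ell$ in the same way. Consider the operator
$$B_g\Xi=g_0^{r+1}\,\mathcal C(\Xi\,\theta_0/g).$$
By the quotient rule, $B_g\Xi$ is a polynomial with rational coefficients in $g,\theta_0,\Xi$ and their derivatives. It is linear in $\Xi$.

Since $B_g(g\eta)=g_0^{r+1}N$, we have
$$B_gP_g-g_0^{r+1}\,\Pi N=g_0^{r+1}(N-\Pi N)-B_g(g\eta-P_g).\tag{11}$$
The left side is holomorphic, with totally positive exponents. By (7) and Proposition 11, the right side is equivariant under $\mathrm{SL}_2(\mathcal O_k)$, of weight
$$\mathbf w'=\mathbf w+(r+1)\,l\,[F:k]\,(1,\dots,1).$$
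So the restriction of (11) to $S_L$ lies in $R\otimes_{\mathbb C}M_{\mathbf w',L}$. By Lemma 4(3), its image under $\ell$ lies in $M_{\mathbf w',L}$.

The operator $\partial_\zeta$ multiplies $q^t$ by $\sigma(t)$. The operator $\partial_{\tau_1}$ multiplies $q^t$ by $\sigma(\operatorname{Tr}_{F/k}t-t)$, and it multiplies the terms of $\theta_0$ by elements of $k$. All of these are scalar multiplications in the $F$-vector space $R$. Each Fourier coefficient of $B_gP_g$ is a finite sum. Hence
$$\ell(B_gP_g)=B_gP_g^\ell,$$
where the operator on the right is the one for $\sigma=1$.

By Proposition 10, $B_gP^\ell_g\in M_{\mathbf w',L}$. Subtracting, we find that $g_0^{r+1}\,\ell(\Pi N)\in M_{\mathbf w',L}$ for every $g$. Lemma 3 now gives (10).

The form $\ell(\Pi N)$ is cuspidal. For $k=\mathbb Q$ this is because its constant term vanishes. For $k\ne\mathbb Q$ it is because $\mathbf w$ is not parallel. Since $c$ is a relation,
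$$\ell\Big(\sum c(m,\mu)\,\pi(m,\mu)\Big)=0.$$
This holds for every $\ell$, so the sum lies in $F\Lambda$. By (8), there are finitely many $\lambda'_i\in F$ and $\alpha'_i\in\bar{\mathbb Q}^\times$ such that
$$\Phi_c(\sigma\mathfrak z)=\sum_i\sigma(\lambda_i')\log|\sigma\alpha_i'|\qquad(\sigma\in\mathcal G).$$

Replace $\sigma$ by $\sigma\sigma'$ and average over $\sigma'\in\operatorname{Gal}(\bar{\mathbb Q}/H)$. This leaves $\sigma\mathfrak z$ and $\sigma(\lambda'_i)$ unchanged. It replaces $\log|\sigma\alpha'_i|$ by a rational multiple of $\log|\sigma\mathrm N_{H(\alpha_i')/H}\,\alpha_i'|$. Finally, expand the $\lambda_i'$ in the given basis and clear denominators. ∎

*Proof of Corollary 2.* Take $V$ to be the quaternion algebra with its reduced norm, so that $b=1$. A pair $(z_1,z_2)$ determines a point $z\in\mathbb D$ with
$$\frac{Q(x_{z^\perp})}{Q(x)}=\frac{1+\cosh\operatorname{dist}(z_1,xz_2)}2.$$
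Also $\Omega(2/(1+t))=2Q_r(t)$. Hence $\Phi_{m,0}(z,1)=-2G^m_{r+1}(z_1,z_2)$.

The algebra $k(\sqrt{D_1})\otimes_kk(\sqrt{D_2})$ acts on $V$ by left and right multiplication, through Hodge endomorphisms. Put $D=D_1D_2$. If $D$ is a square in $k$, then $W$ is a plane and $F=k$, so Theorem 1 gives the claim.

Otherwise that algebra is a field, $W=V$, and $F=k(\sqrt D)$. Write
$$\partial_\zeta=\tfrac12\big(\partial_++\sigma(\sqrt D)\,\partial_-\big),\qquad\partial_{\tau_1}=\tfrac12\big(\partial_+-\sigma(\sqrt D)\,\partial_-\big),$$
where $\partial_+$ and $\partial_-$ multiply $q^t$ by $\operatorname{Tr}_{F/k}t$ and $\operatorname{Tr}_{F/k}(t/\sqrt D)$ respectively. For $b=1$ we have $J(Y,X)=(-1)^rJ(X,Y)$. So $\sigma(\sqrt D)^r\,J(\partial_\zeta,\partial_{\tau_1})$ is a polynomial in $\partial_\pm$ with coefficients in $k$, independent of $\sigma$.

Multiply (11) by $\sigma(\sqrt D)^r$. The preceding argument then applies to every $k$-linear map $\ell:R\to k$ vanishing on $k\Lambda$. Since (8) is now an equality, the function $\sigma\mapsto\sigma(\sqrt D)^r\,\Phi_c(\sigma\mathfrak z)$ lies in $k\Lambda$. Evaluate it at $\sigma=1$. ∎

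## References

Theorem numbers refer to the arXiv versions where these are listed.

[B98] R. Borcherds, *Automorphic forms with singularities on Grassmannians*, Invent. Math. 132 (1998).

[B99] R. Borcherds, *The Gross–Kohnen–Zagier theorem in higher dimensions*, Duke Math. J. 97 (1999).

[Br] J. H. Bruinier, *Regularized theta lifts for orthogonal groups over totally real fields*, arXiv:0908.3076.

[BEY] J. H. Bruinier, S. Ehlen, T. Yang, *CM values of higher automorphic Green functions for orthogonal groups*, Invent. Math. 225 (2021), arXiv:1912.12084.

[BLY] J. H. Bruinier, Y. Li, T. Yang, *Deformations of theta integrals and a conjecture of Gross–Zagier*, arXiv:2204.10604.

[BR] J. H. Bruinier, M. Westerholt-Raum, *Kudla's modularity conjecture and formal Fourier–Jacobi series*, Forum Math. Pi 3 (2015).

[D] P. Deligne, *Variétés de Shimura*, Proc. Sympos. Pure Math. 33, part 2 (1979).

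[GKZ] B. Gross, W. Kohnen, D. Zagier, *Heegner points and derivatives of L-series II*, Math. Ann. 278 (1987).

[GZ] B. Gross, D. Zagier, *Heegner points and derivatives of L-series*, Invent. Math. 84 (1986).

[HM] B. Howard, K. Madapusi Pera, *Arithmetic of Borcherds products*, Astérisque 421 (2020), arXiv:1710.00347.

[Li] Y. Li, *Algebraicity of higher Green functions at a CM point*, Invent. Math. 234 (2023), arXiv:2106.13653.

[McG] W. McGraw, *The rationality of vector valued modular forms associated with the Weil representation*, Math. Ann. 326 (2003).

[Me] A. Mellit, *Higher Green's functions for modular forms*, thesis, Bonn, 2008.

[OT] T. Oda, M. Tsuzuki, *Automorphic Green functions associated with the secondary spherical functions*, Publ. RIMS 39 (2003).

[P] A. Pollack, *Automatic convergence for holomorphic modular forms*, arXiv:2603.00838.

[Sh] G. Shimura, *The special values of the zeta functions associated with Hilbert modular forms*, Duke Math. J. 45 (1978).

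[V] M. Viazovska, *CM values of higher Green's functions*, arXiv:1110.4654.

[Z] Yu. Zarhin, *Hodge groups of K3 surfaces*, J. Reine Angew. Math. 341 (1983).
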